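\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\one{\mathbf 1}
\def\calC{\mathcal C}
\def\calE{\mathcal E}
\def\calK{\mathcal K}
\def\calS{\mathcal S}
\def\calU{\mathcal U}
\def\Hd{\mathcal H^{d-1}}
\def\abar{\bar a}
\def\Wbar{\overline W}
\def\diam{\operatorname{diam}}
\def\Cut{\operatorname{Cut}}

\begin{document}
\title{Large Deviation Theory for Degenerate Random Media:\\ Cracks and the Mumford--Shah Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
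We consider an elliptic problem in dimension $d\ge2$ whose i.i.d.\ conductances have no positive lower bound, and find the exact exponential rate of the lower tail of the effective conductance. The result covers percolation in the whole supercritical phase, as well as uniform, log-normal and stretched exponential media. The rate function is given by a variational fracture problem, of Mumford--Shah or of cohesive type. Conditioned on the rare event, the solution converges to the cracked minimizers of that problem. The rate function has a cusp at the homogenized value, so no Gaussian corrector reproduces it, even for small deviations.
\end{abstract}

\noindent\textbf{Keywords:} stochastic homogenization, large deviations, effective conductance, percolation, free discontinuity problems

\tableofcontents

\section{Introduction}
Homogenization replaces a finely mixed random material by a deterministic one. Anyone who relies on this replacement needs to know how likely it is to fail, and what a failure looks like. We take up both questions for the following problem. Let $d\ge2$, place i.i.d.\ conductances $a_e\ge0$ on the edges of $\Z^d$, and let $L=1/\varepsilon$ be an integer. On the strip $S_L=\Z\times\{0,\dots,L-1\}^{d-1}$, solve
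\begin{equation}\label{eq:pde}
 m\,u_L(x)-L^2\sum_{y\in S_L,\ y\sim x}a_{xy}\big(u_L(y)-u_L(x)\big)=m f(x/L),\qquad 0<x_1<L,
\end{equation}
with $u_L=g_0$ for $x_1\le0$ and $u_L=g_1$ for $x_1\ge L$. Here $m\ge0$, $f$ is continuous on $[0,1]^d$, and we normalize so that $|f|,|g_0|,|g_1|\le1$. This is the lattice form of $mu-\nabla\cdot a(x/\varepsilon)\nabla u=mf$ in a cube with two electrodes and insulated sides.

Our observable is the energy $W_L$ of the solution, defined in \eqref{eq:W}. For $m=0$, $g_0=0$, $g_1=1$ it is the \emph{effective conductance} of the cube. For $m>0$ and $g_0=g_1=0$ it equals $m\int f^2-m\int fu_L$ up to discretization, so its lower tail is the upper tail of $\int fu_L$.

We assume $\E a_e<\infty$ and put $p=P[a_e>0]$ and $\Phi(r)=-\log P[a_e\le1/r]$. Two types of media are treated.
\begin{enumerate}
\item[(i)] \emph{Positive media}: $p=1$, and $\Phi$ is finite and regularly varying at infinity with index $\gamma\in[0,1)$.
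\item[(ii)] \emph{Percolation media}: $p_c<p<1$, where $p_c$ is the bond percolation threshold. Nothing else is assumed. Here $\Phi(r)\to\Phi(\infty)=-\log(1-p)$, and we set $\gamma=0$.
\end{enumerate}

In one dimension the solution is an explicit function of finitely many integrals of $1/a$. Bal, Ghanem and Langmore \cite{BGL} used this to prove a large deviation principle (LDP) when $1/a$ has an exponential moment, and asked how well the Gaussian corrector predicts the tails. For $d\ge2$ there is no such formula. Gaussian fluctuations are now well understood for uniformly elliptic media \cite{BSW,GN,DGO}. There are also strong upper bounds on tails, in the uniformly elliptic case \cite{AKM} and in degenerate or high contrast cases \cite{Boivin,AD,AKL}, but these do not identify a rate. The conductance of percolation has been studied rigorously at least since \cite{GK}. Surface order LDPs are known for geometric quantities: the shape of a finite cluster \cite{Cerf}, the maximal flow \cite{RT,DT}, and the planar isoperimetric constant \cite{HN}. We know of no exact rate for the conductance of a degenerate medium in dimension $d\ge2$.

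The main result (theorem \ref{thm:ldp}) is that, for all media of type (i) or (ii) and all $t>0$,
\begin{equation}\label{eq:intro}
 \lim_{L\to\infty}\frac{-\log P[W_L\le t]}{L^{d-1}\Phi(L)}
 =\min_{u:\ \calE(u)\le t}\frac{\Big(\int_{J_u}|[u]|^{\frac{2\gamma}{1+\gamma}}\,\tau(\nu_u)\,d\Hd\Big)^{1+\gamma}}{(t-\calE(u))^\gamma}.
\end{equation}
Here $\calE$ is the homogenized energy, and $u$ may jump by $[u]$ across a crack $J_u$ with normal $\nu_u$. The norm $\tau$ is the $\ell^1$ norm in case (i), and a multiple of the percolation surface tension in case (ii). For $\gamma=0$ the right side is a constrained form of the problem of Mumford and Shah \cite{MS}, which is also the variational form of Griffith's theory of brittle fracture \cite{FM}. For $\gamma>0$ it describes cohesive fracture. Theorem \ref{thm:cond} shows that the cracks really appear when the rare event occurs.

Two further results concern the question raised in \cite{BGL}. The rate for lowering the conductance by $\delta$ is of order $\delta^{(d-1+\gamma)/d}$ rather than $\delta^2$ (theorem \ref{thm:cusp}). Also, the lower tail is of volume order if and only if $1/a_e$ has an exponential moment (proposition \ref{prop:volume}). We do not identify the volume order rate, nor do we treat observables that are not monotone in the medium.

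Free discontinuity energies have been derived from lattice models before, for instance in \cite{Chambolle,BP}. There the price of breaking a bond is written into the lattice energy. Our energy is quadratic, and the surface term is purely a probabilistic cost. The main difficulty is that weak edges have positive density, whereas the crack involves only about $L^{d-1}$ of them. We separate the two by a repair procedure that increases no gradient on any conducting edge, and therefore loses no constant. Its ingredients are the coarse graining of Pisztora \cite{Pisztora} and a filling of holes related to the coarsening in \cite{AD}. For percolation, the localization by compactness and covering follows Cerf \cite{Cerf}, and we use sprinkling in the spirit of \cite{ACCFR}.

Section \ref{sec:hom} states the homogenization results that we need. Section \ref{sec:ld} states and proves the LDP. The comparison with Gaussian behavior is made in section \ref{sec:gauss}, and examples are given in section \ref{sec:models}. The homogenization lemmas adapt known arguments, and their proofs are postponed to section \ref{sec:homproof}.

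\section{Homogenization}\label{sec:hom}
We write $e=(x,i)$ for the edge from $x$ to $x+e_i$, say that it is \emph{based} at $x$, and put $Dv(e)=v(x+e_i)-v(x)$. The shifts of the medium are denoted $T_x$. Lattice distances and diameters use the sup norm. An edge is \emph{open} if $a_e>0$, and $\theta$ is the probability that the open cluster of the origin is infinite. Let
\[
 U=(0,1)^d,\qquad \Omega=(-1,2)\times(0,1)^{d-1}.
\]
A lattice function $v$ is identified with $x\mapsto v(\lfloor Lx\rfloor)$, and a function on edges is identified with a vector field in the same way. Constants $C$ never depend on $L$.

For a set $B$ of edges let $E_L(v;B)=L^{2-d}\sum_{e\in B,\,e\subset S_L}a_eDv(e)^2$. We omit $B$ when it contains all edges. Then
\begin{equation}\label{eq:W}
 W_L:=\min_v\Big\{E_L(v)+mL^{-d}\sum_{x\in[0,L)^d}(v(x)-f(x/L))^2\Big\},
\end{equation}
where $v$ obeys the boundary conditions. The minimizers are the solutions of \eqref{eq:pde}. We let $u_L$ be the one of least $L^2(U)$ norm. By truncation, $|u_L|\le1$.

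The \emph{homogenized coefficient} is $\abar=\inf_n\abar_n$, where
\begin{equation}\label{eq:cell}
 \abar_n|\xi|^2=n^{-d}\,\E\min\Big\{\sum_{x\in[0,n)^d}\sum_ia_{x,i}\big(\xi_i+D\phi(x,i)\big)^2:\ \phi=0\text{ off }(0,n)^d\Big\}.
\end{equation}
The right side is a multiple of $|\xi|^2$ by lattice symmetry. It is well known that $\abar>0$. Indeed, for small $\delta$ the edges with $a_e>\delta$ are supercritical, so with high probability they contain of order $n^{d-1}$ edge-disjoint crossings of the cube \cite[Theorem 7.68]{Grimmett}. Cauchy--Schwarz and $\abar_{kn}\le\abar_n$ then give a uniform lower bound on $\abar_n$.

We need homogenization to persist on events of very small probability. Let $\Gamma_{N,\delta}$ be the set of sites $x$ that are joined to distance $N$ from $x$ by a path of edges with $a_e>\delta$.

\begin{definition}
A deterministic sequence of media $a^L$, indexed by integers $L\to\infty$, is \emph{typical} if
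\[
 L^{-d}\sum_{x\in L\Omega}\varphi(x/L)\Psi(T_xa^L)\to\E\Psi\int_\Omega\varphi\qquad\text{for all }\varphi\in C(\overline\Omega),
\]
whenever $\Psi$ is continuous on the compact space $[0,\infty]^{\rm edges}$, or $\Psi=\one\{0\in\Gamma_{N,\delta}\}$ with $\delta\ge0$ rational.
\end{definition}

\begin{lemma}\label{lem:typical}
If $r_L\to\infty$ and $r_L=o(L^d)$, there are events $\mathcal G_L$ with $r_L^{-1}\log P[\mathcal G_L^c]\to-\infty$ such that every sequence $a^L\in\mathcal G_L$ is typical.
\end{lemma}

\begin{lemma}\label{lem:bulk}
Let $a^L$ be typical and let $v_L$ be lattice functions. On the edges based in $L\Omega$ put $G_L=L\,Dv_L$, except on a set of $o(L^d)$ edges where $G_L=0$. If $G_L\rightharpoonup G$ weakly in $L^1(\Omega)$, then
\[
 \liminf L^{-d}\sum_ea_e^LG_L(e)^2\ge\abar\int_\Omega|G|^2.
\]
\end{lemma}

The opposite inequality is needed only for simple functions.

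\begin{definition}
A \emph{polyhedral profile} is a pair $(w,\Sigma)$ as follows. The function $w$ maps an open box containing $\overline\Omega$ to $[-1,1]$ and is smooth up to the boundary on each cell of a finite polyhedral partition. It equals $g_0$ near $\{x_1\le0\}$ and $g_1$ near $\{x_1\ge1\}$, and it is continuous off $\Sigma$. The set $\Sigma\subset\{0<x_1<1\}$ is a finite union of closed $(d-1)$-dimensional polytopes with $\Hd$-null overlaps, whose hyperplanes contain no point of $\mathbb Q^d$. We write $w_L(x)=w(x/L)$, extended by $g_0$ and $g_1$ along the strip.
\end{definition}

\begin{lemma}\label{lem:recovery}
Let $(w,\Sigma)$ be a polyhedral profile, let $h>0$, and let $N_h$ be the set of edges within distance $2hL$ of $L\Sigma$. Let $Y_L$ be the minimum of $E_L(w_L+\phi;N_h^c)$ over all $\phi$ with $|\phi|\le L^{-1/2}$ that vanish off $\{0<x_1<L\}$ and at the endpoints of the edges in $N_h$. Then $\limsup\E Y_L\le\abar\int_U|\nabla w|^2$.
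\end{lemma}

These three lemmas do not use the assumptions on $\Phi$.

\section{Large Deviations}\label{sec:ld}
\subsection{The rate function and the main theorems}
We first recall the surface tension of percolation with $p_c<p<1$. A \emph{cylinder} is a set $Z=F+[-h,h]\nu$, where $F$ is a closed $(d-1)$-cube of side $\rho$ with unit normal $\nu$. The top and bottom of $LZ$ consist of its sites at height at least $hL-1$ and at most $-hL+1$. Let $\Cut_L(Z)$ be the event that no open path in $LZ$ joins them. There are a norm $\tau_p$ and a constant $C=C(d,p)$ such that, for every cylinder, as $L\to\infty$,
\begin{equation}\label{eq:tension}
 \tau_p(\nu)\rho^{d-1}-Ch\rho^{d-2}-o(1)\le-\frac{\log P[\Cut_L(Z)]}{L^{d-1}}\le\tau_p(\nu)\rho^{d-1}+o(1).
\end{equation}
See \cite[Chapter 11]{Cerf}. There the cut is pinned along the boundary of $LF$, and the limit is exactly $\tau_p(\nu)\rho^{d-1}$. One pins a cut by closing the edges along the lateral boundary, which accounts for the term $Ch\rho^{d-2}$. Define
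\[
 s_L=L^{d-1}\Phi(L),\qquad \beta=\frac{2\gamma}{1+\gamma},\qquad
 \tau(\nu)=\begin{cases}|\nu|_1&\text{in case (i)},\\ \tau_p(\nu)/\Phi(\infty)&\text{in case (ii)}.\end{cases}
\]
Since $\gamma<1$, we have $s_L=O(L^{d-c})$ for some $c>0$.

A function belongs to $SBV(\Omega)$ if its distributional gradient is a finite measure of the form $\nabla u\,dx+[u]\nu_u\Hd|_{J_u}$; see \cite{AFP}. Let $\calU$ be the set of $u\in SBV(\Omega)$ with $|u|\le1$, $u=g_0$ for $x_1<0$ and $u=g_1$ for $x_1>1$. Cracks along the electrodes are thus part of $J_u$. Put
\[
 \calE(u)=\int_U\abar|\nabla u|^2+m\theta(u-f)^2,\qquad
 \calS(u)=\int_{J_u}|[u]|^\beta\tau(\nu_u)\,d\Hd.
\]
The homogenized value of $W_L$ is $\Wbar=\min\{\calE(u):u\in\calU\cap H^1(\Omega)\}$. With the conventions $0^0=1$ and $0/0=0$, let
\[
 I(u,t)=\begin{cases}\calS(u)^{1+\gamma}/(t-\calE(u))^\gamma,&\calE(u)\le t,\\ \infty,&\calE(u)>t,\end{cases}
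 \qquad I(t)=\inf_{u\in\calU}I(u,t).
\]

\begin{theorem}\label{thm:ldp}
For media of type (i) or (ii) and every $t>0$,
\[
 \lim_{L\to\infty}s_L^{-1}\log P[W_L\le t]=-I(t).
\]
The infimum defining $I(t)$ is attained. The function $I$ is finite and continuous on $(0,\infty)$. It is strictly decreasing on $(0,\Wbar]$ and vanishes for $t\ge\Wbar$.
\end{theorem}

In particular, $P[t'<W_L\le t]$ also has rate $I(t)$ whenever $0<t'<t\le\Wbar$.

Let $\calC_L$ be the set of sites whose open cluster has diameter at least $\log L$. In case (i) this is every site. Let $\mathcal M_t$ be the set of minimizers of $I(\cdot,t)$.

\begin{theorem}\label{thm:cond}
For media of type (i) or (ii) and all $t,\eta>0$,
\[
 \limsup_{L\to\infty}s_L^{-1}\log P\Big[\inf_{u\in\mathcal M_t}\|(u_L-u)\one_{\calC_L}\|_{L^2(U)}\ge\eta\ \Big|\ W_L\le t\Big]<0.
\]
\end{theorem}

For $y>0$ define
\begin{equation}\label{eq:k}
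 k_\gamma(y)=\inf_{c>0}(cy+c^{-\gamma})=(1+\gamma)(y/\gamma)^{\gamma/(1+\gamma)},\qquad k_0(y)=1.
\end{equation}

\begin{remark}
Splitting the range of $W_L$ into short intervals, we deduce from theorem \ref{thm:ldp} that for $\lambda>0$
\[
 -s_L^{-1}\log\E e^{-\lambda s_LW_L}\to\inf_{t>0}\,(\lambda t+I(t))=\inf_{u\in\calU}\big\{\lambda\calE(u)+k_\gamma(\lambda)\calS(u)\big\}.
\]
For $\gamma=0$ the limiting Cram\'er functional is therefore exactly the minimum of an anisotropic Mumford--Shah functional.
\end{remark}

\subsection{Tools from percolation and from the calculus of variations}
Besides \eqref{eq:tension} and textbook inequalities, we use four known results. Call $\psi$ a \emph{gauge} if $\psi(0)=0$, $\psi$ is positive, concave and nondecreasing on $(0,\infty)$, and $\psi(h)/h\to\infty$ as $h\downarrow0$.
\begin{enumerate}
\item[(T1)] \cite[Section 7.4]{Grimmett}, \cite{PP}. Let $p>p_c$. The probability that the configuration restricted to a cube of side $5K$ has two distinct clusters of diameter at least $K$ tends to $0$ as $K\to\infty$.
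\item[(T2)] \cite[Lemma 2]{Timar}. Join points of $\Z^d$ at sup distance one. In this graph, the neighbors of a finite connected set that lie in the infinite component of its complement form a connected set.
\item[(T3)] \cite[Theorem 4.7]{AFP}. Let $\psi$ be a gauge, and let $w_k$ be uniformly bounded $SBV$ functions on a bounded interval with $w_k\to w$ in $L^1$. If $\int|w_k'|^{3/2}+\sum\psi(|[w_k]|)$ is bounded, then $w\in SBV$, $w_k'\rightharpoonup w'$, and $\sum\psi(|[w]|)\le\liminf\sum\psi(|[w_k]|)$.
\item[(T4)] \cite[Theorem 1.1, Corollaries 2.1 and 2.2]{CFI}. Let $u\in SBV(\Omega)$ with $\nabla u\in L^2$ and $\calS(u)<\infty$. There are functions $u^j$, each affine on the simplices of a locally finite decomposition of $\R^d$, with $u^j\to u$ in $L^1(\Omega)$, $\nabla u^j\to\nabla u$ in $L^2(\Omega)$ and $\calS(u^j)\to\calS(u)$.
\end{enumerate}

\subsection{Separating cracks from small defects}
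We use an integer $K$ and a number $\delta_0>0$, chosen in lemma \ref{lem:peierls}. The \emph{block} $z\in\Z^d$ is $Q_z=Kz+[0,K)^d$, and blocks are adjacent as in (T2). Let $Q_z^j$ be the union of the $Q_{z'}$ with $|z'-z|_\infty\le j$. A site is \emph{anchored} if its open cluster has diameter at least $K$. This is decided by the edges within distance $K$ of the site.

The block $z$ is \emph{good} if $Q_z$ contains an anchored site, and any two anchored sites of $Q_z^1$ are joined in $Q_z^2$ by a path of edges with $a_e\ge\delta_0$. Otherwise it is \emph{bad}. This depends only on the edges of $Q_z^2$.

A connected component of bad blocks is \emph{large} if its diameter, counted in blocks, is at least $\ell=(\log L)^2$. Otherwise it is \emph{small}. The set $B$ of \emph{crack edges} consists of the edges based in $Q_z^2$, as $z$ ranges over the large components that meet $L\Omega$.

The \emph{hull} of a finite component is what remains after deleting the infinite component of its complement. It has the same diameter as the component. The set $\partial H$ of outer neighbors of a hull $H$ consists of good blocks, and it is connected by (T2). If one component meets the hull of another, then its hull is contained in that hull. If neither of two hulls $H,H'$ contains the other, then the connected set $H\cup\partial H$ avoids the component generating $H'$, and hence avoids $H'$.

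A \emph{hole} is a maximal hull of a small component. A good block outside all holes is \emph{free}. By the last paragraph, $\partial H$ consists of free blocks for every hole $H$. Every block is free, or lies in a hole, or lies in a large component, and these cases are exclusive.

\begin{lemma}\label{lem:peierls}
One can choose $K$, $\delta_0$ and $\eta_0>0$ so that the following hold for large $L$.
\begin{enumerate}
\item[(a)] If $c\ge0$ and $\E e^{c(a_e)}\le1+\eta_0$, then $\E\exp\sum_{e\in B}c(a_e)\le2$.
\item[(b)] Outside an event of probability at most $\exp(-L^d/(\log L)^C)$,
\begin{equation}\label{eq:holes}
 \sum_{\text{holes }H\subset L\Omega}(1+\diam H)^{7d}\le CL^d.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_d^n$ bound the number of connected sets of $n$ blocks that contain a given block. Fix $q_0>0$ with $\varrho:=2(2q_0)^{5^{-d}}\le1/(2C_d)$. For large $K$, with high probability $Q_z$ meets the infinite cluster and, by (T1), all anchored sites of $Q_z^1$ are joined by open paths in $Q_z^2$. Given $K$, for small $\delta_0$ it is unlikely that an edge of $Q_z^2$ has $0<a_e<\delta_0$. So we can arrange $P[z\text{ is bad}]\le q_0$. Choose $\eta_0$ with $(1+\eta_0)^{d(5K)^d}\le1+q_0$.

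The product of $e^{c(a_e)}$ over the edges based in $Q_z^2$ is at least $1$ and has mean at most $1+q_0$. Its integral over the event that $z$ is bad is therefore at most $2q_0$. Now let $\mathcal Z$ be a finite set of blocks, and let $B(\mathcal Z)$ be the set of edges based in $\bigcup_{z\in\mathcal Z}Q_z^2$. Some residue class modulo $5$ contains at least $5^{-d}|\mathcal Z|$ of these blocks, and their sets $Q_z^2$ are disjoint. By independence,
\[
 \E\Big[\one_{\{\mathcal Z\text{ is bad}\}}\exp\sum_{e\in B(\mathcal Z)}c(a_e)\Big]\le(2q_0)^{5^{-d}|\mathcal Z|}\,2^{|\mathcal Z|}=\varrho^{|\mathcal Z|}.
\]
With $c=0$ this shows that the component of a given block has at least $n$ elements with probability at most $2^{-n}$. In particular all components are finite. Sum the display over all disjoint unions $\mathcal Z$ of connected sets that have at least $\ell$ elements and meet $L\Omega$. The result is at most $\exp(CL^d\sum_{n\ge\ell}2^{-n})$, which tends to $1$. This proves (a).

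For (b), let $X_z$ equal $(1+\text{diameter of the component of }z)^{7d}$ if $z$ lies in a small component, and $0$ otherwise. Then $\E X_z\le C$ and $X_z\le(1+\ell)^{7d}$, and $X_z$ depends only on the edges within $\ell+3$ blocks of $z$. Split $\sum_zX_z$ into $O(\ell^d)$ sums of independent terms, and apply Hoeffding's inequality to each.
\end{proof}

Let $\Omega_L$ be the set of sites of $L\Omega$ at distance more than $\sqrt L$ from its boundary. Functions on $\Omega_L$ are extended by zero, and sums involving their gradients run only over edges inside $\Omega_L$. The next lemma repairs a function on the small defects.

\begin{lemma}\label{lem:repair}
Suppose that $L$ is large and \eqref{eq:holes} holds. For each $v:S_L\to[-1,1]$ there is $\tilde v:\Omega_L\to[-1,1]$ such that:
\begin{enumerate}
\item[(a)] $\tilde v=v$ at the anchored sites outside the holes, and $|D\tilde v|\le|Dv|$ on every open edge;
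\item[(b)] $L^{-d}\sum_{e\notin B}|L\,D\tilde v(e)|^{3/2}\le C(1+E_L(v))$, where closed edges are included in the sum;
\item[(c)] $\tilde v(x)=v(x)$ if $v$ is constant within distance $\sqrt L$ of $x$ and no crack edge is based at $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
All blocks used below are within $O(K\ell)$ of $\Omega_L$, and so lie in $L\Omega$. We give each block an interval $V_z$. For free $z$ it is the convex hull of the values of $v$ at the anchored sites of $Q_z^1$. Adjacent free blocks have intersecting intervals, and since $z$ is good,
\begin{equation}\label{eq:osc}
 |V_z|^2\le C\sum_{e\subset Q_z^2}a_eDv(e)^2.
\end{equation}
For $z$ in a hole $H$ let $V_z=V_H:=\bigcup_{z'\in\partial H}V_{z'}$. This is an interval because $\partial H$ is connected. For $z$ in a large component let $V_z=[-1,1]$. Now any two adjacent blocks have intersecting intervals.

If $x\in Q_z$ is anchored, let $\tilde v(x)$ be the point of $V_z$ nearest to $v(x)$. On each cluster of non-anchored sites, let $\tilde v$ be the midpoint of $V_z$ for one block $z$ that the cluster meets.

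The first claim in (a) and claim (c) follow directly. An open edge joins two non-anchored sites or two anchored sites. In the first case $D\tilde v=0$. In the second case nothing has changed unless an endpoint lies in a hole $H$. The other endpoint then lies in $H$, or it lies in $\partial H$ and its value already belongs to $V_H$. So both values have been projected onto $V_H$, and projection is a contraction. This proves (a).

Let $e\notin B$ be based in $Q_z$. The values of $\tilde v$ at its endpoints lie in intervals $V_{z'}$ with $|z'-z|_\infty\le2$, and none of these blocks is in a large component. Hence $|D\tilde v(e)|\le\sum_{|z'-z|_\infty\le2}|V_{z'}|$. For a free block we use $(L|V_z|)^{3/2}\le1+L^2|V_z|^2$. For a hole, the Cauchy--Schwarz and Young inequalities give
\[
 |H|(L|V_H|)^{3/2}\le|H||\partial H|^{3/4}\Big(L^2\sum_{z\in\partial H}|V_z|^2\Big)^{3/4}\le|H|^4|\partial H|^3+L^2\sum_{z\in\partial H}|V_z|^2.
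\]
A block borders at most $3^d$ holes. Summing, and using \eqref{eq:holes} and \eqref{eq:osc}, we get (b).
\end{proof}

\begin{lemma}\label{lem:sbv}
Let $\psi$ be a gauge. Suppose that $v_L:\Omega_L\to[-1,1]$ and edge sets $B=B_L$ satisfy
\[
 L^{-d}\sum_{e\notin B}|L\,Dv_L|^{3/2}+L^{1-d}\sum_{e\in B}\psi(|Dv_L|)\le C.
\]
Then $v_L$ is bounded in $BV(\Omega)$. If $v_L\to u$ in $L^1(\Omega)$, then $u\in SBV(\Omega)$, the fields $G_L=L\,Dv_L\one_{\{e\subset\Omega_L,\,e\notin B\}}$ converge weakly to $\nabla u$ in $L^{3/2}$, and
\[
 \int_{J_u}\psi(|[u]|)\,|\nu_u|_1\,d\Hd\le\liminf L^{1-d}\sum_{e\in B}\psi(|Dv_L|).
\]
\end{lemma}
\begin{proof}
The $BV$ bound holds because $h\le C\psi(h)$ on $[0,2]$. Passing to a subsequence, we may assume that the lower limit is a limit and that $v_L\to u$ in $L^1$ on almost every line parallel to an axis.

Fix a direction $i$ and a box $\Omega'\Subset\Omega$. On the segment of $\Omega'$ with transverse coordinate $y$, interpolate $v_L$ affinely along the edges outside $B$, and by a single jump along each edge in $B$. Let $b_L(y)$ be the integral of $|G_L(\cdot,i)|^{3/2}$ on this segment, and let $j_L(y)$ be the sum of $\psi$ over its jumps. For almost every $y$, (T3) applies along any subsequence on which $b_L(y)+j_L(y)$ is bounded. By Fatou's lemma such subsequences exist for almost every $y$. Hence the slice $u^y$ is in $SBV$, and for every $\eta>0$
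\[
 \sum\psi(|[u^y]|)\le\liminf\,(j_L+\eta b_L)(y).
\]
Integrate in $y$, let $\eta\to0$, sum over $i$, and let $\Omega'\uparrow\Omega$. The slicing theorems \cite[Theorems 3.107 and 3.108]{AFP} give $u\in SBV(\Omega)$ and the stated inequality.

Finally let $\varphi\in C_c(\Omega')$ and $F_L(y)=\int(G_L(\cdot,i)-\partial_iu)\varphi\,dx_i$. By (T3), $F_L\one_{\{b_L+j_L\le N\}}\to0$ almost everywhere. The set $\{b_L+j_L>N\}$ has measure at most $C/N$, and the $F_L$ are uniformly integrable. So $\int F_L\,dy\to0$, which identifies the weak limit.
\end{proof}

\subsection{The upper bound}
\begin{proposition}\label{prop:upper}
Let $t_L\to t$ and $R<\infty$. Suppose that, along a sequence $L\to\infty$, events $A_L\subset\{W_L\le t_L\}$ satisfy
\begin{equation}\label{eq:AL}
 P[A_L]\ge e^{-(R+o(1))s_L}.
\end{equation}
Then there is $u\in\calU$ with $I(u,t)\le R$. Moreover, along a subsequence there are media $a^L\in A_L$ whose solutions satisfy $\|(u_L-u)\one_{\calC_L}\|_{L^2(U)}\to0$.
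\end{proposition}

The proof occupies the rest of this subsection. We repeatedly pass to subsequences and shrink $A_L$, always preserving \eqref{eq:AL}.

\medskip\noindent\emph{Step 1: the cost of the crack edges.}
We may discard any event of probability $O(e^{-(R+\zeta)s_L})$ with $\zeta>0$. By lemma \ref{lem:typical}, and lemma \ref{lem:peierls} with $c$ constant, we may thus assume that $A_L\subset\mathcal G_L$, and that \eqref{eq:holes} and $|B|\le Cs_L$ hold on $A_L$. Let $\tilde u_L$ be the repair of $u_L$. In case (ii) we have $|B|\le CL^{d-1}$, so $\tilde u_L$ satisfies the hypothesis of lemma \ref{lem:sbv} with $\psi=\one_{(0,\infty)}$.

In case (i) we need a sharper count. Let $\zeta=1/j$ be so small that $\zeta<1/2$, $e^\zeta<1+\eta_0$ and $\gamma_+:=\gamma+\zeta<1$. Put $\gamma_-=\max(\gamma-\zeta,0)$ and
\[
 c(a)=\zeta+(1-\zeta)\Phi(1/a)\one_{\{a\le\delta\}}.
\]
Since $e^{-\Phi(1/a)}=P[a_e\le a]$, writing $a_e$ as the quantile of a uniform variable gives
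\[
 \E e^{c(a_e)}\le e^\zeta\Big(1+\int_0^{P[a_e\le\delta]}s^{\zeta-1}\,ds\Big).
\]
This is at most $1+\eta_0$ for small $\delta$. Moreover, for small $\delta$ and large $L$,
\[
 c(a)\ge(1-2\zeta)\,\Phi(L)\min_\pm\,(La)^{-\gamma_\pm}\qquad\text{for all }a>0.
\]
For $a\le\delta$ this follows from Potter's bounds \cite[Theorem 1.5.6]{BGT} and the monotonicity of $\Phi$. For $a>\delta$ it follows from $\Phi(L)L^{-\gamma_+}\to0$. By lemma \ref{lem:peierls}(a) and Markov's inequality, we may assume that on $A_L$
\[
 L^{1-d}\sum_{e\in B}\min_\pm\,(La_e)^{-\gamma_\pm}\le\frac{R+\zeta}{1-2\zeta}.
\]
By a diagonal argument we may assume this for every such $\zeta$, once $L\ge L(\zeta)$.

For $\lambda>0$ the function $\psi_{\zeta,\lambda}(h)=\min_\pm k_{\gamma_\pm}(\lambda h^2)$, $h>0$, defines a gauge. Taking $La_e$ as the competitor in \eqref{eq:k} and using lemma \ref{lem:repair}(a), we get
\begin{equation}\label{eq:cost}
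 L^{1-d}\sum_{e\in B}\psi_{\zeta,\lambda}(|D\tilde u_L|)\le\lambda E_L(u_L;B)+\frac{R+\zeta}{1-2\zeta}.
\end{equation}
So the hypothesis of lemma \ref{lem:sbv} holds in this case too.

\medskip\noindent\emph{Step 2: a deterministic limit.}
Let $\mu_L$ be the measure on $\overline\Omega$ that places mass $L^{1-d}|D\tilde u_L(e)|+L^{2-d}a_eD\tilde u_L(e)^2$ at $x/L$, for each edge $e=(x,i)$ of $\Omega_L$. On $A_L$ the pair $(\tilde u_L,\mu_L)$ lies in a fixed compact metrizable set, for $L^1$ convergence of functions and weak convergence of measures. Cover this set by finitely many small balls, keep the most probable one, and diagonalize. We obtain a deterministic pair $(u,\mu)$ such that
\[
 (\tilde u_L,\mu_L)\to(u,\mu)\quad\text{uniformly on }A_L.
\]
Since $|B|=o(L^d)$, lemmas \ref{lem:sbv} and \ref{lem:repair}(c) show that $u\in\calU$.

\medskip\noindent\emph{Step 3: the bulk energy.}
Choose any $a^L\in A_L$. This sequence is typical, so lemmas \ref{lem:repair}(a), \ref{lem:sbv} and \ref{lem:bulk} give
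\[
 \liminf E_L(u_L;B^c)\ge\abar\int_U|\nabla u|^2.
\]

Next we compare $u_L$ with $u$. Let $N\ge K$ and let $\delta>0$ be rational. By \eqref{eq:holes}, at most $CL^d/N$ sites lie in holes whose diameter, counted in sites, is at least $N$. Let $x\in\Gamma_{N,\delta}$ be any other site with $x+[-N,N]^d\subset\Omega_L$. Its path to distance $N$ contains an anchored site outside the holes: either $x$ itself, or the first site after the path leaves the hole containing $x$. At that site $\tilde u_L=u_L$. Summing increments along the path gives
\[
 |u_L(x)-\tilde u_L(x)|^2\le C_{N,\delta}\sum_{e\subset x+[-N,N]^d}a_eDu_L(e)^2.
\]
The sum of the right side over $x$ is $O(L^{d-2})$. Therefore
\[
 \limsup\|(u_L-u)\one_{\Gamma_{N,\delta}}\|_{L^2(U)}^2\le C/N.
\]
By typicality, $\one_{\Gamma_{N,\delta}}$ converges weakly-$*$ to the constant $P[0\in\Gamma_{N,\delta}]$. As $\delta\downarrow0$ this constant increases to $P[0\in\Gamma_{N,0}]\ge\theta$. So the last display also holds with $\delta=0$. Since $\calC_L\subset\Gamma_{N,0}$ for large $L$, letting $N\to\infty$ proves the convergence claimed in the proposition. It also gives $\liminf\int_U(u_L-f)^2\ge\theta\int_U(u-f)^2$. Altogether,
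\begin{equation}\label{eq:budget}
 \calE(u)+\limsup E_L(u_L;B)\le t.
\end{equation}
It remains to bound $\calS(u)$.

\subsubsection{Positive media}
Combine \eqref{eq:cost}, \eqref{eq:budget} and lemma \ref{lem:sbv}. As $\zeta\to0$ we have $\psi_{\zeta,\lambda}(h)\to k_\gamma(\lambda)h^\beta$, so Fatou's lemma gives
\[
 k_\gamma(\lambda)\,\calS(u)-\lambda\,(t-\calE(u))\le R\qquad\text{for all }\lambda>0.
\]
By \eqref{eq:k}, the supremum of the left side over $\lambda$ is $I(u,t)$. This proves the proposition in case (i).

\subsubsection{Percolation media}
Here the entropy of the crack matters, and we must compare with \eqref{eq:tension}. By lemma \ref{lem:sbv}, the measure $\sigma=\tau_p(\nu_u)\Hd|_{J_u}$ is finite. Fix a small $\kappa>0$. For $x\in J_u$, orient $\nu=\nu_u(x)$ so that the one-sided limits satisfy $u^+>u^-$. Let $Z=Z(x,\rho)$ be a cylinder centered at $x$ with axis $\nu$, side $\rho$ and $h=\kappa\rho$. For $\Hd$-almost every $x\in J_u$ there is $M_x<\infty$ such that, for all small $\rho$,
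\begin{equation}\label{eq:density}
 |\rho^{1-d}\sigma(Z)-\tau_p(\nu)|\le\kappa,\qquad \mu(Z)<M_x\rho^{d-1}.
\end{equation}
The first bound holds because $J_u$ is rectifiable. The second holds because a finite measure has finite upper $(d-1)$-density $\Hd$-almost everywhere. Fix such an $x$ and write $n=\rho L$.

Let $\mathcal N_L(Z)$ be the following event, which depends on parameters $M,\delta,\eta>0$: \emph{some set of at most $Mn^{d-1}$ edges separates the top from the bottom in $LZ$, and at most $\eta n^{d-1}$ of these edges have $a_e>\delta$.} It involves only the edges in $LZ$.

We claim that there is $M=M(x)$ such that, for any $\delta$ and $\eta$, we have $A_L\subset\mathcal N_L(Z)$ when $\rho$ is small and then $L$ is large. For $y$ in the middle third of $(u^-,u^+)$, let $\Pi_y$ be the edge boundary of $\{\tilde u_L>y\}$ in $LZ$. Since $Z$ is closed, $\mu_L(Z)\le M_x\rho^{d-1}$ on $A_L$ for large $L$. The coarea formula and Cauchy--Schwarz give
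\begin{align*}
 \int|\Pi_y|\,dy&\le L^{d-1}\mu_L(Z)\le M_xn^{d-1},\\
 \int|\Pi_y\cap\{a_e>\delta\}|\,dy&\le\big(Cn^d\,\delta^{-1}L^{d-2}\mu_L(Z)\big)^{1/2}\le C(M_x\rho/\delta)^{1/2}n^{d-1}.
\end{align*}
Choose $y$ for which both counts are at most $9/(u^+-u^-)$ times these bounds.

Call a site of $LZ$ \emph{misplaced} if it has positive height and $\tilde u_L\le y$, or negative height and $\tilde u_L>y$. Because $x$ is a jump point and $\tilde u_L\to u$ in $L^1$, for large $L$ there are at most $\omega(\rho)n^d$ misplaced sites, where $\omega(\rho)\to0$ as $\rho\to0$. By averaging, there is $k\in[2,\kappa n-2]$ such that at most $C\omega(\rho)n^{d-1}/\kappa$ of them have height within $1$ of $\pm k$. The set
\[
 \{\text{height}>k\}\cup\{\text{height}>-k,\ \tilde u_L>y\}
\]
contains the top and avoids the bottom. Each of its boundary edges either lies in $\Pi_y$, or crosses height $\pm k$ and has a misplaced endpoint. This proves the claim, with $M=1+9M_x/(u^+-u^-)$.

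We now estimate $P[\mathcal N_L(Z)]$. Let $q_\delta=P[a_e\le\delta]$, which decreases to $1-p$ as $\delta\downarrow0$. First choose $r\in(0,p/2)$ with $(1-r)^M\ge e^{-\kappa}$. Next choose $\delta$ so small that $(1-r)q_\delta<1-p$ and $1-q_\delta>p/2$. The equation
\[
 (1-r)q_\delta+r'(1-q_\delta)=1-p
\]
then defines $r'\in(0,1)$. Finally choose $\eta$ with $(r')^\eta\ge e^{-\kappa}$.

Given the medium, mark the edges independently, with probability $1-r$ if $a_e\le\delta$ and with probability $r'$ otherwise. The unmarked edges form a Bernoulli percolation with parameter exactly $p$. On $\mathcal N_L(Z)$, the whole separating set is marked with conditional probability at least $e^{-2\kappa n^{d-1}}$. Hence, by \eqref{eq:tension}, for large $L$
\begin{equation}\label{eq:local}
 P[\mathcal N_L(Z)]\le e^{2\kappa n^{d-1}}P[\Cut_L(Z)]\le\exp\big(-(\tau_p(\nu)-C\kappa)\rho^{d-1}L^{d-1}\big),
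\end{equation}
where $C$ depends only on $d$ and $p$.

The cylinders that are small enough for \eqref{eq:density} and for the claim form a Vitali class for almost all of $J_u$. For any disjoint family of them, $\sum\rho^{d-1}\le C\sigma(\Omega)<\infty$. The Vitali theorem for Hausdorff measure \cite[Theorem 1.10]{Falconer} therefore gives finitely many disjoint cylinders $Z_j$ with $\sum_j\sigma(Z_j)\ge\sigma(\Omega)-\kappa$. For large $L$, the events $\mathcal N_L(Z_j)$ all contain $A_L$, and they are independent. By \eqref{eq:AL}, \eqref{eq:local} and \eqref{eq:density},
\[
 R\,\Phi(\infty)\ge\sum_j(\tau_p(\nu_j)-C\kappa)\rho_j^{d-1}\ge(1-C\kappa)(\sigma(\Omega)-\kappa).
\]
Letting $\kappa\to0$ gives $\calS(u)\le R$. Together with \eqref{eq:budget}, this completes the proof of proposition \ref{prop:upper}. \qed

\subsection{The lower bound}
\begin{proposition}\label{prop:lower}
If $u\in\calU$ and $\calE(u)<t$, then $\liminf s_L^{-1}\log P[W_L\le t]\ge-I(u,t)$.
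\end{proposition}
\begin{proof}
We may assume $\calS(u)<\infty$. Let $\eta>0$ be so small that $t_*:=t-\calE(u)-5\eta>0$.

\emph{Step 1: approximation.} There is a polyhedral profile with
\begin{equation}\label{eq:profile}
 \calE(w)<\calE(u)+\eta,\qquad\int_\Sigma|[w]|^\beta\tau(\nu)\,d\Hd<\calS(u)+\eta,
\end{equation}
where again $0^0=1$. To construct it, first compress $u$ slightly in the $x_1$ direction, so that it is constant near each electrode. Apply (T4) and truncate the approximants at $\pm1$. They remain piecewise affine, their gradients and jumps do not increase, and they now converge in $L^2$. Restore the boundary values with a smooth cutoff in $x_1$ that varies only where the compressed $u$ is constant. The resulting error in $\calE$ tends to zero along the sequence, by the $L^2$ convergence. Let $\Sigma$ be the union of the faces across which the approximant jumps, restricted to the support of the cutoff. Finally, dilate by a factor slightly larger than $1$ about a generic point of $U$. This enlarges the domain and removes all rational points from the hyperplanes.

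\emph{Step 2: making the crack.} For all small $h$ we find a decreasing event $\calK_L$ with
\begin{equation}\label{eq:Kprob}
 \limsup-s_L^{-1}\log P[\calK_L]\le(\calS(u)+C\eta)^{1+\gamma}/t_*^\gamma.
\end{equation}
On this event there will be a function $w_L'$ with $|w'_L|\le1$, equal to $w_L$ beyond distance $hL$ from $L\Sigma$, such that
\begin{equation}\label{eq:Kenergy}
 E_L(w_L';N_h)\le\|\nabla w\|_\infty^2L^{-d}\sum_{e\in N_h}a_e+t_*+o(1).
\end{equation}

In case (i) take $w_L'=w_L$. Choose $\eta'>0$ so small that \eqref{eq:profile} still holds with $|[w]|+\eta'$ in place of $|[w]|$. On $\Sigma$ put
\[
 c(y)=\frac{t_*}{\calS(u)+\eta}\,\big(|[w](y)|+\eta'\big)^{-2/(1+\gamma)}.
\]
Let $\calK_L$ be the event that $a_e\le c(y_e)/L$ for every edge $e\subset S_L$ that meets $L\Sigma$, where $Ly_e$ is the crossing point. For the $O(L^{d-2})$ edges near lower dimensional faces, use $1$ in place of $c(y_e)$. A face with normal $\nu$ is crossed by $(|\nu|_1+o(1))L^{d-1}$ edges per unit area. So the energy of the crossing edges is at most $\int_\Sigma c\,[w]^2\tau+o(1)\le t_*+o(1)$. All other edges have $|Dw_L|\le\|\nabla w\|_\infty/L$, which gives \eqref{eq:Kenergy}. Also $\Phi(L/c)/\Phi(L)\to c^{-\gamma}$ locally uniformly in $c>0$. The left side of \eqref{eq:Kprob} is thus at most $\int_\Sigma c^{-\gamma}\tau$, which obeys the required bound.

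In case (ii), choose disjoint closed $(d-1)$-cubes $F_j$ inside the faces of $\Sigma$ that cover all of $\Sigma$ except for area $\eta$. For small $h$ the cylinders $Z_j=F_j+[-h,h]\nu_j$ are disjoint, they meet $\Sigma$ only in $F_j$, and their total lateral area is at most $\eta$. Let $\calK_L$ be the event that all $\Cut_L(Z_j)$ occur, and that every edge meeting $L(\Sigma\setminus\bigcup F_j)$ or the lateral boundary of some $LZ_j$ is closed. Harris' inequality and \eqref{eq:tension} give \eqref{eq:Kprob}.

Extend the restrictions of $w$ to the upper and lower halves of $Z_j$ by even reflection. This gives Lipschitz functions $w^+$ and $w^-$ on $Z_j$. Put $w_L'(x)=w^+(x/L)$ at the sites joined to the top by an open path in $LZ_j$, and $w_L'(x)=w^-(x/L)$ at the other sites of $LZ_j$. Outside the cylinders put $w_L'=w_L$. On $\calK_L$ we have $w_L'=w_L$ at the top and the bottom. Hence $|Dw_L'|\le\|\nabla w\|_\infty/L$ on every open edge, which gives \eqref{eq:Kenergy}.

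\emph{Step 3: the bulk.} Let $\mathcal D_N$ be the set of sites of $[0,L)^d$ whose open cluster has diameter at least $N$. With $Y_L$ from lemma \ref{lem:recovery}, set
\[
 X_L=Y_L+\|\nabla w\|_\infty^2L^{-d}\sum_{e\in N_h}a_e+mL^{-d}\sum_{x\in\mathcal D_N}(w-f)^2(x/L).
\]
This variable is nonnegative and increasing in the medium. For $h$ small and $N$ large, $\limsup\E X_L\le\calE(u)+2\eta$. By Markov's inequality, the decreasing event $\{X_L\le\calE(u)+3\eta\}$ has probability bounded away from zero. By Harris' inequality, its intersection with $\calK_L$ has probability at least $P[\calK_L]/C$.

On this intersection, take the trial function $w_L'+\phi$, where $\phi$ attains $Y_L$. On each open cluster of diameter less than $N$ that lies in $\{0<x_1<L\}$, replace it by one of the values of $f(\cdot/L)$ on that cluster. This does not increase $E_L$. By \eqref{eq:Kenergy},
\[
 W_L\le X_L+t_*+C_wh+o(1),
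\]
which is less than $t$ for small $h$ and large $L$. Now use \eqref{eq:Kprob} and let $\eta\to0$.
\end{proof}

\subsection{Proof of theorems \ref{thm:ldp} and \ref{thm:cond}}
A piecewise constant approximation of $f$ shows that $I(t)<\infty$. We next show that
\begin{equation}\label{eq:strict}
 I(t)=\inf\{I(u,t):\ u\in\calU,\ \calE(u)<t\}.
\end{equation}
Suppose $\calE(u)=t$ and $I(u,t)<\infty$. Take a Lebesgue point $x_0\in U$ at which the integrand of $\calE(u)$ is positive. Let $u^r$ equal $f(x_0)$ on the ball of radius $r$ about $x_0$, and $u$ elsewhere. For small $r$ we have $\calE(u^r)\le t-r^d/C$ and $\calS(u^r)\le\calS(u)+Cr^{d-1}$. This settles the case $\gamma=0$. If $\gamma>0$, then $\calS(u)=0$ and $I(u^r,t)\le Cr^{d-1-\gamma}\to0$. So \eqref{eq:strict} holds.

Proposition \ref{prop:lower} and \eqref{eq:strict} give the lower bound in theorem \ref{thm:ldp}. Proposition \ref{prop:upper} with $A_L=\{W_L\le t\}$ gives the upper bound. Applied with $R=I(t)$, it also gives a minimizer.

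The function $I$ is nonincreasing, and it is left continuous by \eqref{eq:strict}. If $t_k\downarrow t$, choose $L_k\to\infty$ with $s_{L_k}^{-1}\log P[W_{L_k}\le t_k]\ge-I(t_k)-1/k$. Proposition \ref{prop:upper} gives $I(t)\le\lim I(t_k)$, so $I$ is continuous. We have $I(t)=0$ exactly when some $u$ with $\calS(u)=0$ has $\calE(u)\le t$, that is, when $t\ge\Wbar$.

Now let $0<t<t'\le\Wbar$ and $u\in\mathcal M_t$, so that $\calS(u)>0$. If $\gamma>0$, then $I(u,t')<I(u,t)$. If $\gamma=0$, take $x_0\in\Omega$ in the support of $\Hd|_{J_u}$, and let $g$ be the value at the nearer electrode. Points have zero capacity because $d\ge2$. So there is a Lipschitz cutoff $0\le\chi\le1$ that vanishes near $x_0$, equals $1$ outside a small ball, and has $\|1-\chi\|_{H^1}$ as small as we like. Then $w=g+\chi(u-g)$ belongs to $\calU$, with $\calE(w)<t'$ and $\calS(w)<\calS(u)$. In both cases $I(t')<I(t)$. This proves theorem \ref{thm:ldp}.

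If theorem \ref{thm:cond} failed, the intersection of its event with $\{W_L\le t\}$ would satisfy \eqref{eq:AL} with $R=I(t)$ along a subsequence. Proposition \ref{prop:upper} would then give media in this event whose solutions converge to an element of $\mathcal M_t$. This is a contradiction. \qed

\section{Comparison with Gaussian behavior}\label{sec:gauss}
In this section and the next, $m=0$, $g_0=0$ and $g_1=1$. Thus $W_L$ is the effective conductance and $\Wbar=\abar$.

\subsection{The rate function near the homogenized value}
A Gaussian corrector at the central limit scale predicts that $-\log P[W_L\le\abar-\delta]$ is of order $\delta^2L^d$. Theorem \ref{thm:ldp} shows that the power of $L$ is wrong. The power of $\delta$ is wrong as well.

\begin{theorem}\label{thm:cusp}
For media of type (i) or (ii) there is $C<\infty$ such that, for all small $\delta>0$,
\[
 C^{-1}\delta^{(d-1+\gamma)/d}\le I(\abar-\delta)\le C\delta^{(d-1+\gamma)/d}.
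\]
In particular $I$ has infinite slope at $\abar$ and is not convex.
\end{theorem}

The lower bound says that a small crack releases little energy. Estimates of this kind are familiar from the study of crack initiation \cite{CGP}.

\begin{proof}
Note that $(d-1+\beta)(1+\gamma)-d\gamma=d-1+\gamma$. For the upper bound, start from $u=x_1$ and replace it by $1/2$ on a central ball of volume $2\delta/\abar$. Then $\calE(u)=\abar-2\delta$ and $\calS(u)\le C\delta^{(d-1+\beta)/d}$, which suffices.

For the lower bound we prove that every $u\in\calU$ satisfies
\begin{equation}\label{eq:release}
 \Delta:=1-\int_U|\nabla u|^2\le C\,\calS(u)^{d/(d-1+\beta)}.
\end{equation}
This is enough. If $\calE(u)\le\abar-\delta$, then $\Delta\ge\delta/\abar$, and
\[
 I(u,\abar-\delta)\ge\calS(u)^{1+\gamma}/(\abar\Delta)^\gamma\ge\Delta^{(d-1+\gamma)/d}/C.
\]

Let $\eta$ be a small constant. Since $\Delta\le1$, \eqref{eq:release} follows if $\Delta\le Cn^{-d}$ for every integer $n\ge1$ with $n^{d-1+\beta}\int_{J_u}|[u]|^\beta\le\eta$. On the strip $\R\times(0,n)^{d-1}$, put $w(x)=nu(x/n)-x_1$ in $nU$ and $w=0$ elsewhere. With $X=\|\nabla w\|_{L^2}$, which we may assume finite,
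\[
 \int_{J_w}|[w]|^\beta\le\eta,\qquad n^d\Delta=-2\int\partial_1w-X^2.
\]

Tile the strip by unit cubes $Q$. Let $Q^*$ be the union of $Q$ and its neighbors, and let $c_Q$ be a median of $w$ on $Q^*$. Let $X_Q^2$ and $S_Q$ be the contributions of $Q^*$ to $X^2$ and to $\int_{J_w}|[w]|^\beta$. For $k>0$ the functions $\min((w-c_Q)^\pm,k)^2$ vanish on half of $Q^*$, and their jumps are at most $2k^{2-\beta}|[w]|^\beta$. The $L^1$ Poincar\'e inequality in $BV$, followed by Young's inequality, gives
\[
 \int_{Q^*}\min(|w-c_Q|,k)^2\le C\big(X_Q^2+(1+k^2)S_Q\big).
\]
Apply this to neighbors $Q,Q'$ with $k=|c_Q-c_{Q'}|$. The two left sides add up to at least $k^2/2$. For small $\eta$ the terms containing $k^2$ on the right can be absorbed, so
\[
 |c_Q-c_{Q'}|^2\le C(X_Q^2+X_{Q'}^2+S_Q+S_{Q'}).
\]
Let $\bar w=\sum\chi_Qc_Q$, for a uniformly Lipschitz partition of unity subordinate to the $Q^*$, and let $z=w-\bar w$. Summing the last two displays gives, for $k\ge1$,
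\[
 \|\nabla z\|_{L^2}\le C(X+1),\qquad|\{|z|\ge k\}|\le C(X^2/k^2+1).
\]
The function $\bar w$ is Lipschitz with bounded support, so $\int\partial_1\bar w=0$. The truncation of $z$ at $\pm k$ also has bounded support. Its distributional $x_1$ derivative therefore has integral zero, and the jump part of this derivative has mass at most $Ck$. Hence
\[
 \Big|\int\partial_1w\Big|\le\Big|\int_{|z|<k}\partial_1z\Big|+\int_{|z|\ge k}|\nabla z|\le Ck+C(X/k+1)(X+1).
\]
For a large fixed $k$ this is at most $X^2/2+C$. Thus $n^d\Delta\le C$.
\end{proof}

\begin{remark}
For percolation media the Gaussian prediction already fails at small scales. Partition the sites between the electrodes into $O((L/r)^d)$ boxes of side at most $r$. The edges touching one of these boxes carry a fraction at least $\delta=(r/L)^d/C$ of the energy, and closing its boundary edges removes that fraction. Hence
\[
 P[W_L\le(1-\delta)t]\ge\delta\,e^{-Cr^{d-1}}P[W_L\le t].
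\]
Take $t$ to be a median of $W_L$. The cost $r^{d-1}$ is much smaller than $\delta^2L^d$ as soon as $\delta\gg L^{-d/(d+1)}$.
\end{remark}

\subsection{When is the tail of volume order?}
The exponential moment assumed in \cite{BGL} is the exact threshold for the classical speed $L^d$.

\begin{proposition}\label{prop:volume}
Assume only that $\E a_e<\infty$ and $p>p_c$, and let $0<t<\abar$. Then $\limsup L^{-d}\log P[W_L\le t]<0$ if and only if $\E e^{c/a_e}<\infty$ for some $c>0$.
\end{proposition}
\begin{proof}
If the $L^{d-1}$ edges between $x_1=0$ and $x_1=1$ all have $a_e\le t/L$, then $W_L\le t$. This has probability $\exp(-L^{d-1}\Phi(L/t))$. Without an exponential moment we have $\liminf\Phi(L/t)/L=0$, so the upper limit is $0$.

Conversely, suppose that the moment is finite, but that $P[W_L\le t]\ge e^{-o(L^d)}$ along a subsequence. Apply Cram\'er's bound to the variables $a_e^{-1}\one_{\{a_e^{-1}>N\}}$ for each $N$, and use lemma \ref{lem:typical}. We obtain a typical sequence of media with $W_L\le t$ along which $1/a$ is uniformly integrable on $\Omega$. By Cauchy--Schwarz and the energy bound, $L\,Du_L$ is uniformly integrable too. Any weak limit $G$ has $\int_UG_1=1$. Lemma \ref{lem:bulk} gives $t\ge\abar\int|G|^2\ge\abar$, a contradiction.
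\end{proof}

\section{Model Problems}\label{sec:models}
\subsection{Bernoulli percolation}
Let $a_e\in\{0,1\}$ with $p_c<p<1$. For every $t>0$,
\[
 \lim_{L\to\infty}-\frac{\log P[W_L\le t]}{L^{d-1}}=\min\Big\{\int_{J_u}\tau_p(\nu_u)\,d\Hd:\ u\in\calU,\ \abar\int_U|\nabla u|^2\le t\Big\}.
\]
The whole lower tail is thus determined by two classical quantities, the homogenized conductivity and the surface tension of the Wulff construction.

\subsection{Uniform and log-normal media}
If $a_e$ is uniform on $(0,1)$, then $s_L=L^{d-1}\log L$. If $\log a_e$ is centered Gaussian with variance $\sigma^2$, then $s_L\sim L^{d-1}(\log L)^2/(2\sigma^2)$. In both cases
\[
 I(t)=\min\Big\{\int_{J_u}|\nu_u|_1\,d\Hd:\ u\in\calU,\ \int_U|\nabla u|^2\le t/\abar\Big\},
\]
so the rate is a universal function of $t/\abar$. For $d=2$ the network is isomorphic to its planar dual. In the log-normal case $1/a_e$ has the same law as $a_e$, and so $1/W_L$ has the same law as $W_L$. The upper tail $P[W_L\ge t]$ then has rate $I(1/t)$, and both tails are identified.

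\subsection{Powers of chi-squared variables}
Let $1/a_e=X_e^k$, where $X_e$ is chi-squared with more than $2k$ degrees of freedom. For $k=1$ these are the building blocks of the convolved media in \cite{BGL}, and the lower tail is of volume order by proposition \ref{prop:volume}. For any $k>1$ we have $\Phi(r)\sim r^{1/k}/2$. The speed drops to $L^{d-1+1/k}/2$, and the rate is given by \eqref{eq:intro} with the cohesive crack energy $\int_{J_u}|[u]|^{2/(k+1)}|\nu_u|_1\,d\Hd$.

\section{Proof of the Homogenization Results}\label{sec:homproof}
\subsection{Proof of lemma \ref{lem:typical}}
By density it suffices to consider countably many pairs $(\varphi,\Psi)$, with $\Psi$ bounded and depending on finitely many edges. Each average splits into finitely many sums of independent terms. By Hoeffding's inequality, for large $L$ the first $k$ averages are within $1/k$ of their limits, outside an event of probability $e^{-c_kL^d}$. Let $k=k(L)\to\infty$ so slowly that this bound applies and $c_{k(L)}L^d/r_L\to\infty$. \qed

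\subsection{Proof of lemma \ref{lem:bulk}}
We use stochastic two-scale convergence, in the spirit of \cite{ZP}, followed by a truncation.

\emph{Step 1.} Pass to a subsequence that realizes the lower limit. By typicality, the measures $L^{-d}\sum_x\delta_{(x/L,T_xa^L)}$ converge weakly to $\pi=dx\otimes P$. Weight the same sums by $G_L(x,i)$. A weakly convergent sequence in $L^1$ is uniformly integrable, so along a further subsequence the weighted measures converge to $F_i\,\pi$ with $F_i\in L^1(\pi)$. Testing with functions of $x$ alone gives $\E F(x,\cdot)=G(x)$.

The identity $G_L(x,i)+G_L(x+e_i,j)=G_L(x,j)+G_L(x+e_j,i)$ fails at only $o(L^d)$ sites. By uniform integrability it passes to the limit, so for almost every $x$
\begin{equation}\label{eq:curl}
 F_i+F_j\circ T_{e_i}=F_j+F_i\circ T_{e_j}\qquad P\text{-almost surely}.
\end{equation}
For continuous functions $\Psi_i$, the inequality $aG^2\ge\min(a,N)(2\Psi G-\Psi^2)$ gives
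\[
 \liminf L^{-d}\sum_ea_e^LG_L(e)^2\ge\sum_i\int\min(a_{0,i},N)(2\Psi_iF_i-\Psi_i^2)\,d\pi.
\]
By approximation this holds for bounded measurable $\Psi_i$. Taking truncations of $F_i$ and letting $N\to\infty$, we bound the lower limit from below by $\int_\Omega\E\sum_ia_{0,i}F_i^2\,dx$.

\emph{Step 2.} It remains to show that if $F\in L^1(P)$ satisfies \eqref{eq:curl} and $\E F=\xi$, then $\E\sum_ia_{0,i}F_i^2\ge\abar|\xi|^2$. We may assume that the left side is finite. By \eqref{eq:curl} there is a random function $\phi$ with $\phi(0)=0$ and $D\phi(x,i)=F_i\circ T_x-\xi_i$. Each $T_{e_i}$ is ergodic, so the $L^1$ ergodic theorem gives $\max_{x\in[0,n]^d}\E|\phi(x)|=o(n)$.

Let $\eta\in(0,1)$, and let $\phi'$ be the truncation of $\phi$ at $\pm\eta^2n$. Let $\chi$ be a cutoff that vanishes off $(0,n)^d$, equals $1$ at depth $\eta n$, and has $|D\chi|\le1/(\eta n)$. Use $\chi\phi'$ in \eqref{eq:cell}. On every edge,
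\[
 |\xi_i+D(\chi\phi')(x,i)|\le|F_i\circ T_x|+2|\xi|+1.
\]
The left side equals $|F_i\circ T_x|$ unless the edge is in the boundary layer or $|\phi|>\eta^2n$ at an endpoint. The latter event has probability $o(1)$, uniformly in the edge. Since $a_{0,i}(|F_i|+2|\xi|+1)^2$ is integrable,
\[
 \abar|\xi|^2\le\limsup\abar_n|\xi|^2\le\E\sum_ia_{0,i}F_i^2+C_F\,\eta.
\]
Let $\eta\to0$. \qed

\subsection{Proof of lemma \ref{lem:recovery}}
Fix $n$. Consider the cubes $nz+[0,n]^d\subset[0,L)^d$ that contain no endpoint of an edge in $N_h$. Let $\xi_z=\nabla w(nz/L)$, or $0$ where this is undefined. On each such cube put $\phi=\phi_z/L$, where $\phi_z$ minimizes the translate of \eqref{eq:cell} with slope $\xi_z$. By truncation we may take $|\phi_z|\le Cn$. Put $\phi=0$ elsewhere. This $\phi$ is admissible for large $L$.

Outside $N_h$ and these cubes, only $o(L^d)$ edges have $Dw_L\ne0$, and they contribute $o(1)$ to the expected energy. The gradient of $w$ is bounded, and it is continuous off a closed null set. So $L\,Dw_L-\xi_z$ tends to zero in mean square over the edges of the cubes. Since $\E a_e<\infty$, the triangle inequality gives $\limsup\E Y_L\le\abar_n\int_U|\nabla w|^2$. Take the infimum over $n$. \qed

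\begin{thebibliography}{99}\small
\bibitem{ACCFR} M. Aizenman, J. T. Chayes, L. Chayes, J. Fr\"ohlich and L. Russo. On a sharp transition from area law to perimeter law in a system of random surfaces. \emph{Comm. Math. Phys.} 92 (1983).
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford, 2000.
\bibitem{AD} S. Armstrong and P. Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{AKL} S. Armstrong, T. Kuusi and A. Loher. Homogenization at a polynomial scale in high contrast. arXiv:2609.27647.
\bibitem{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.
\bibitem{BGL} G. Bal, R. Ghanem and I. Langmore. Large deviation theory for a homogenized and ``corrected'' elliptic ODE. arXiv:1012.0763.
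\bibitem{BGT} N. Bingham, C. Goldie and J. Teugels. \emph{Regular Variation}. Cambridge, 1987.
\bibitem{BSW} M. Biskup, M. Salvi and T. Wolff. A central limit theorem for the effective conductance: linear boundary data and small ellipticity contrasts. arXiv:1210.2371.
\bibitem{Boivin} D. Boivin. Tail estimates for homogenization theorems in random media. arXiv:math/0607073.
\bibitem{BP} A. Braides and A. Piatnitski. Overall properties of a discrete membrane with randomly distributed defects. \emph{Arch. Ration. Mech. Anal.} 189 (2008).
\bibitem{Cerf} R. Cerf. \emph{The Wulff Crystal in Ising and Percolation Models}. Lecture Notes in Math. 1878, Springer, 2006.
\bibitem{Chambolle} A. Chambolle. Image segmentation by variational methods: Mumford and Shah functional and the discrete approximations. \emph{SIAM J. Appl. Math.} 55 (1995).
\bibitem{CGP} A. Chambolle, A. Giacomini and M. Ponsiglione. Crack initiation in brittle materials. \emph{Arch. Ration. Mech. Anal.} 188 (2008).
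\bibitem{CFI} S. Conti, M. Focardi and F. Iurlano. Approximation of $SBV$ functions with possibly infinite jump set. arXiv:2309.16557.
\bibitem{DT} B. Dembin and M. Th\'eret. Large deviation principle for the cutsets and lower large deviation principle for the maximal flow in first passage percolation. arXiv:2102.11601.
\bibitem{DGO} M. Duerinckx, A. Gloria and F. Otto. The structure of fluctuations in stochastic homogenization. arXiv:1602.01717.
\bibitem{Falconer} K. Falconer. \emph{The Geometry of Fractal Sets}. Cambridge, 1985.
\bibitem{FM} G. Francfort and J.-J. Marigo. Revisiting brittle fracture as an energy minimization problem. \emph{J. Mech. Phys. Solids} 46 (1998).
\bibitem{GN} A. Gloria and J. Nolen. A quantitative central limit theorem for the effective conductance on the discrete torus. arXiv:1410.5734.
\bibitem{Grimmett} G. Grimmett. \emph{Percolation}, second edition. Springer, 1999.
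\bibitem{GK} G. Grimmett and H. Kesten. First-passage percolation, network flows and electrical resistances. \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984).
\bibitem{HN} C. Hirsch and K. Nam. Large deviations for the isoperimetric constant in 2D percolation. arXiv:2309.14882.
\bibitem{MS} D. Mumford and J. Shah. Optimal approximations by piecewise smooth functions and associated variational problems. \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{PP} M. Penrose and A. Pisztora. Large deviations for discrete and continuous percolation. \emph{Adv. Appl. Probab.} 28 (1996).
\bibitem{Pisztora} A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{RT} R. Rossignol and M. Th\'eret. Lower large deviations and laws of large numbers for maximal flows through a box in first passage percolation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 46 (2010).
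\bibitem{Timar} \'A. Tim\'ar. Boundary-connectivity via graph theory. arXiv:0711.1713.
\bibitem{ZP} V. Zhikov and A. Pyatnitskii. Homogenization of random singular structures and random measures. \emph{Izv. Math.} 70 (2006).
\end{thebibliography}
\end{document}
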